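\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\ACWO}{\mathsf{AC}_{\mathsf{WO}}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\PPr}{\mathsf{PP}}
\newcommand{\HS}{\mathsf{HS}}
\newcommand{\Ord}{\mathsf{Ord}}
\newcommand{\cG}{\mathscr G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\power}{\mathcal P}
\newcommand{\forces}{\Vdash}
\newcommand{\res}{{\upharpoonright}}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rng}{rng}
\DeclareMathOperator{\supp}{supp}
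\DeclareMathOperator{\id}{id}

\title{Prescribing the Order of the Cardinals With $\DC_\kappa$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Karagila showed that every partial order embeds into the cardinals of a model of $\ZF+\DC_{<\kappa}$. We make the embedding exact: for every set $\cZ$ and arbitrarily large $\kappa$ there is a model of $\ZF+\DC_{<\kappa}+\ACWO$ in which $\power(\cZ)$ is isomorphic to an initial segment of the cardinals $\geq\kappa$, for injections and surjections alike. When $\cZ$ is finite we compute all the cardinals of the model. It follows that the axiom of choice is not implied by $\DC_\kappa$ together with the Partition Principle and the absence of infinite decreasing sequences and infinite antichains of cardinals. We also show that the partial orders which embed into the cardinals whenever choice fails are exactly the suborders of products of two ordinals.
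\end{abstract}
\maketitle

\section{Introduction}

Without the axiom of choice any partial order may occur among the cardinals. This is a theorem of Jech \cite{Jech66}, and Karagila \cite{Kar14} proved that it remains true in the presence of $\DC_{<\kappa}$, by embedding $(\power(\cZ),\subseteq)$ into the cardinals for an arbitrary set $\cZ$. One can even embed all the partial orders of a model into its own cardinals (see \cite{Kar19}, which also surveys the history and credits earlier work of Forti and Honsell), and Shen and Zhou \cite{SZ} prescribe the injective and the surjective orders separately.

These theorems produce cardinals in a given configuration, but they do not say which other cardinals come along. In this paper we control those as well. For $|\cZ|<\kappa$ we embed $\power(\cZ)$ into the cardinals of a model of $\ZF+\DC_{<\kappa}$ and choice for well-ordered families, so that every cardinal below the image, even in the surjective order, is either in the image or smaller than $\kappa$ (Theorem~\ref{thm:interval}). For finite $\cZ$ we determine the entire class of cardinals (Theorem~\ref{thm:all}). For example, if $\cZ$ is a singleton then there is a cardinal $\mathfrak r$ such that the cardinals which are not well-ordered are exactly the $\mathfrak r\cdot\mu+\nu$, for alephs $\kappa\leq\mu\leq\nu$, and they are compared coordinatewise.

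It is an old question whether the axiom of choice follows from the absence of infinite decreasing sequences of cardinals (see \cite{BM,HT,BK}). In \cite{Kar14} it is shown that no $\DC_\kappa$ excludes such sequences, and this is taken as a hint that the answer may be positive. Feldman and Orhon \cite{FO} conjectured that choice does not follow from the finiteness of all antichains of cardinals, although it does follow from any fixed finite bound on their size, a result which goes back to Tarski. We show that the two assertions together do not imply choice, even with the help of $\DC_\kappa$ and the Partition Principle (Theorem~\ref{thm:wqo}).

Finally, we prove that the model obtained from a singleton is optimal: it embeds only those partially ordered sets which every failure of choice must embed. These turn out to be the suborders of products of two ordinals (Theorem~\ref{thm:unavoidable}).

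\subsection{Attribution}
The closest earlier work is the recent preprint of OpenAI \cite{OAI}, which shows that the Partition Principle does not imply choice. Its model satisfies choice for well-ordered families, and has a set $A$ such that every non-empty set is an image of some $A\times\eta$ with $\eta$ an ordinal, and every image of $A$ is well-orderable or equinumerous with $A$. It follows quickly that every cardinal of that model has the form $|A|\cdot\mu+\nu$. So if one asks only for $\DC_\omega$, then Theorem~\ref{thm:wqo} can be deduced from \cite{OAI}. The plan of Proposition~\ref{prop:classify} also appears there: one sorts the elements of a set by their filters of supports, keeps these filters generated by few elements, and realizes each of them many times. Our grafts correspond to the ``probes'' of \cite{OAI}. The slicing argument in Theorem~\ref{thm:all} follows \cite{RS,OAI}.

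The construction itself is different, and uses no result of \cite{OAI}. There the supports are governed by a monoid with a strictly monotone real-valued height, which leaves no room for the uncountable chains of supports that we use to obtain $\DC_{<\kappa}$. We force the semilattice of supports by small approximations instead, and control its filters through the order of the forcing.

\section{Basic Definitions}

Throughout, $\fM$ is a countable transitive model of $\ZFC$. Our notation for symmetric extensions is that of \cite{Kar14}, and the general theory is in \cite[Chapter~15]{Jech03}. A forcing $\PP$, a group $\cG$ acting on it and a normal filter $\cF$ of subgroups determine the class $\HS$ of hereditarily symmetric names. If $G$ is generic then $\fN=\HS^G$ is a transitive model of $\ZF$ with $\fM\subseteq\fN\subseteq\fM[G]$. We write $\{\dot a_i\mid i\in I\}^\bullet$ for $\{(1_\PP,\dot a_i)\mid i\in I\}$, and similarly for pairs and sequences. The Symmetry Lemma states that $p\forces\varphi(\dot a)$ if and only if $\pi p\forces\varphi(\pi\dot a)$.

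\begin{lemma}[{\cite[Section~2]{Kar14}}]\label{lem:DC}
If $\PP$ is $\kappa$-closed and $\cF$ is $\kappa$-complete, then $\fN$ satisfies $\DC_{<\kappa}$, that is, $\DC_\lambda$ for all $\lambda<\kappa$.
\end{lemma}

\begin{fact}\label{fact:def}
Let $H\in\cF$. If $a\in\fN$ is definable in $\fN$ from parameters which have names in $\HS$ fixed by $H$, then $a$ has such a name.
\end{fact}
\begin{proof}
Take all pairs $(p,\dot u)$ where $\dot u\in\HS$ has rank below a large enough bound, and $p$ forces that $\dot u$ belongs to the set so defined. This name is fixed by $H$, by the Symmetry Lemma.
\end{proof}

We write $|A|\leq|B|$ if $A$ injects into $B$, and $|A|\leq^*|B|$ if $A$ is empty or an image of $B$. The \textbf{Partition Principle}, $\PPr$, says that these relations coincide, and $\ACWO$ says that every well-ordered family of non-empty sets has a choice function. An \textbf{embedding} of orders preserves and reflects the order. Products of orders are ordered coordinatewise.

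A \textbf{semilattice} is a non-empty partial order $A$ in which any two elements have a meet $x\wedge y$. We write $A\res x$ for $\{u\in A\mid u\leq x\}$. A \textbf{filter} of $A$ is a non-empty subset which is closed upwards and under meets. A subset $H$ of a filter $F$ is \textbf{coinitial} in $F$, or \textbf{generates} $F$, if every member of $F$ lies above a member of $H$.

Until Section~\ref{sec:ext} we fix an uncountable cardinal $\kappa$ of $\fM$ with $\kappa^{<\kappa}=\kappa$, and call a set \textbf{small} if it has size less than $\kappa$. Any regular uncountable $\kappa$ acquires this property when we add a Cohen subset to it, and doing so adds no sequences of ordinals of length less than $\kappa$.

\section{Amalgamating Semilattices}

Let $A$ be a subsemilattice of $B$. We write $A\sqsubseteq B$ if the following hold.
\begin{enumerate}
\item[(E1)] If $y\in B$ lies below some member of $A$, then there is a greatest member of $A$ below $y$. We denote it by $y^A$.
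\item[(E2)] If $F$ is a filter of $B$ which meets $A$, and $F\cap A$ is not coinitial in $F$, then there are $y\in F$ as in (E1) and a lower bound $c\in A$ of $F\cap A$ such that $y^A<c$.
\end{enumerate}
In (E2) we have $c\nleq y$. Thus a filter can only go beyond its trace on $A$ by losing a lower bound which belongs to $A$. Note also that $y$ may be replaced by any smaller member of $F$.

\begin{lemma}\label{lem:ext}
\begin{enumerate}
\item If $A\neq\varnothing$ is downward closed in $B$, then $A\sqsubseteq B$.
\item If $A\sqsubseteq B$ and $x\in A$, then $A\res x\sqsubseteq B\res x$.
\item The relation $\sqsubseteq$ is transitive.
\item If $B$ is the union of a $\sqsubseteq$-directed family, then $A\sqsubseteq B$ for all $A$ in the family.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is clear, since $F\cap A$ is coinitial in every filter $F$ which meets $A$. For (2), apply (E2) to the upward closure in $B$ of a filter of $B\res x$. Then $c\leq x$, and we replace $y$ by $y\wedge x$.

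(3) Let $A\sqsubseteq B\sqsubseteq C$. Then (E1) holds with $y^A=(y^B)^A$. Let $F$ be a filter of $C$ which meets $A$ and in which $F\cap A$ is not coinitial. If $F\cap A$ is not coinitial in $F\cap B$, we use $A\sqsubseteq B$. Otherwise $F\cap B$ is not coinitial in $F$, so there are $y\in F$ and a lower bound $c\in B$ of $F\cap B$ with $y^B<c$. We may assume that $y$ is below a member of $A$. If $c\in A$ we are done. If not, consider the filter $F'=\{v\in B\mid c\leq v\}$. It includes $F\cap A$, and $F'\cap A$ is not coinitial in it. Hence there are $v\geq c$ and a lower bound $c'\in A$ of $F'\cap A$ with $v^A<c'$. Since $y^A\leq y^B<c\leq v$, we get $y^A\leq v^A<c'$.

(4) Each instance of (E1) takes place in one member of the family. For (E2), take $u\in F$ with no member of $F\cap A$ below it, take $A'\sqsupseteq A$ in the family with $u\in A'$, and apply (E2) to $F\cap A'$.
\end{proof}

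A \textbf{net} in $A$ is a function $d$ from a small subset of $\kappa$ onto a non-empty downward directed subset of $A$. Its \textbf{tails} are its restrictions to the sets $\{i\mid d(i)\leq u\}$, for $u\in\rng d$. Two nets are \textbf{parallel} if their ranges generate the same filter. This does not depend on the ambient semilattice. Two nets \textbf{intersect} if $d(i)=d'(i)$ for some $i$. A net and its tails are pairwise parallel and pairwise intersecting.

We define a forcing $\QQ$ in $\fM$. A condition $q$ consists of:
\begin{itemize}
\item a semilattice $A_q$ whose universe is a small subset of $\kappa$;
\item a small partial function $e_q$ from $A_q\times\kappa$ to $A_q$, with $e_q(u,i)\leq u$;
\item a small set $\Sigma_q$ of nets in $A_q$, closed under tails, in which any two parallel nets intersect.
\end{itemize}
We let $s\leq q$ if $A_q\sqsubseteq A_s$, $e_q\subseteq e_s$ and $\Sigma_q\subseteq\Sigma_s$. By Lemma~\ref{lem:ext} this is a partial order, and the union of a decreasing sequence of length less than $\kappa$ is a lower bound for it. Also $|\QQ|=\kappa$.

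For $x\in A_q$, the condition $q\res x$ consists of $A_q\res x$, the restriction of $e_q$ to $(A_q\res x)\times\kappa$, and the nets of $\Sigma_q$ with range in $A_q\res x$. If $s\leq q$ then $s\res x\leq q\res x$. We say that $q$ and $s$ \textbf{meet along} $x$ if $A_q\cap A_s=A_q\res x$ and $q\res x=s\res x$.

\begin{lemma}\label{lem:amalg}
In each of the following cases we obtain a common extension of the given conditions by taking the unions of their universes, of their functions $e$ and of their sets of nets, with the order described.
\begin{enumerate}
\item \textup{(Substitution)} Suppose that $s\leq q\res x$, that $x$ is the maximum of $A_s$, and that $A_s\cap A_q=A_q\res x$. Take both orders, and for $u\in A_s$ and $v\in A_q$ put $u\leq v$ when $u\leq v\wedge x$ in $A_s$. The result, denoted by $q[s]$, satisfies $q[s]\res x=s$ and
\[q[s]\res y=(q\res y)[s\res(x\wedge y)]\qquad\text{for all }y\in A_q.\]
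\item \textup{(Union)} Suppose that we have finitely many conditions, any two of which meet along some point. Take the union of their orders.
\item \textup{(Graft)} Suppose that $q$ and $s$ meet along $b$, and that $F$ is a filter of $A_q$ with a lower bound $c\in A_q$ such that $b<c$. Take both orders, and put every member of $A_s$ below every member of $F$. In the result $A_s$ is downward closed.
\end{enumerate}
\end{lemma}
\begin{proof}
We check the semilattices first.

(1) The relation is a partial order which induces the given orders, and $A_s$ is the set of points below $x$. The meet of $u\in A_s$ and $v\in A_q$ is $u\wedge(v\wedge x)$, computed in $A_s$. Meets in $A_q$ are preserved, since $u\leq v,v'$ implies $u\leq v\wedge v'\wedge x$. Condition (E1) for $A_q$ follows from $A_q\res x\sqsubseteq A_s$. A filter which omits $x$ is a subset of $A_q$. If a filter $H$ contains $x$, then $H\cap A_s$ is coinitial in $H$ and $H\cap(A_q\res x)$ is coinitial in $H\cap A_q$, so (E2) also follows from $A_q\res x\sqsubseteq A_s$. The two formulas are immediate from the definition.

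(2) If $u\leq v$ in one condition and $v$ belongs to another, then $u\leq v$ in the other as well. So the union is a partial order in which each of the given semilattices is downward closed. If $q$ and $s$ meet along $x$, the meet of $u\in A_q$ and $v\in A_s$ is $(u\wedge x)\wedge(v\wedge x)$. Now use Lemma~\ref{lem:ext}(1).

(3) Since $b<c$, the filter $F$ is disjoint from $A_s$, and its members already lie above $A_q\cap A_s$. So the relation is a partial order which induces the given orders, $A_s$ is downward closed, and the members of $A_q$ above any $u\in A_s\setminus A_q$ are exactly those of $F$. Meets in $A_q$ are preserved because $F$ is closed under meets. The meet of $u\in A_s$ and $v\in A_q$ is $u$ if $v\in F$, and otherwise it is $(u\wedge b)\wedge v\in A_q$. We have (E1) with $u^{A_q}=u\wedge b$.

For (E2), let $H$ be a filter which meets $A_q$, and let $u\in H$ have no member of $H\cap A_q$ below it. Then $u\in A_s$, and $u\wedge v\notin A_q$ for all $v\in H$. Therefore $H\cap A_q\subseteq F$. So $c$ is a lower bound of $H\cap A_q$, and $u^{A_q}\leq b<c$.

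In all three cases the union of the functions $e$ is a function. It remains to check the nets. Any two of the given conditions can be named $q$ and $s$ so that $A_s$ is downward closed, and every net of $\Sigma_q$ with range in $A_s$ belongs to $\Sigma_s$. If $d\in\Sigma_q$ is parallel to $d'\in\Sigma_s$, then some tail of $d$ has range in $A_s$. This tail is in $\Sigma_s$ and is parallel to $d'$, so it intersects $d'$. Hence so does $d$.
\end{proof}

\section{Embedding Power Sets Onto Intervals of Cardinals}

Let $\cZ\in\fM$ be small and non-empty. This section is devoted to the following theorem.

\begin{theorem}\label{thm:interval}
There is a symmetric extension $\fN$ of $\fM$, with the same alephs and the same sequences of ordinals of length less than $\kappa$, which satisfies $\ZF+\DC_{<\kappa}+\ACWO$ and contains a sequence $\langle R_z\mid z\in\cZ\rangle$ of sets which are not well-orderable, such that the following holds in $\fN$. For $Q\subseteq\cZ$ let $D_Q=\kappa\cup\bigcup_{z\in Q}(\{z\}\times R_z)$. Then:
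\begin{enumerate}
\item $Q\subseteq Q'\iff|D_Q|\leq|D_{Q'}|\iff|D_Q|\leq^*|D_{Q'}|$;
\item if $|Y|\leq^*|D_\cZ|$, then $|Y|<\kappa$ or $|Y|=|D_Q|$ for some $Q\subseteq\cZ$.
\end{enumerate}
\end{theorem}

Every partial order on $\cZ$ embeds into $\power(\cZ)$, and $\kappa$ may be taken as large as we like. So (1) gives the embedding theorem of \cite{Kar14} for partially ordered sets, now with $\ACWO$, and (2) is the exactness.

Let $\PP$ be the full product $\QQ^\cZ$, with a maximum added. It is $\kappa$-closed and has size $\kappa$. Hence it preserves cardinals, and every small subset of $\fM$ in the extension belongs to $\fM$. We use this without further mention.

The group and the filter are those of \cite[Section~3]{Kar14}. The group $\cG$ consists of the sequences $\pi=\langle\pi_z\mid z\in\cZ\rangle$ of permutations of $\kappa$, acting on $\cZ\times\kappa$ by $\pi(z,\alpha)=(z,\pi_z\alpha)$. The filter $\cF$ is generated by the pointwise stabilizers $\fix(E)$ of small sets $E\subseteq\cZ\times\kappa$. The condition $\pi p$ is obtained by renaming the points of each $A_{p(z)}$ according to $\pi_z$. The indices $i$ in $e(u,i)$ and in $d(i)$ are not moved. Let $G$ be generic and let $\fN=\HS^G$. By Lemma~\ref{lem:DC}, $\fN\models\DC_{<\kappa}$.

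The union of the $z$-th coordinates of the conditions in $G$ consists of a semilattice $X_z$, a function $e_z$ and a set of nets $\Sigma_z$. By Lemma~\ref{lem:ext}(4), $A_{p(z)}\sqsubseteq X_z$ holds in $\fM[G]$ for all $p\in G$. Any unused ordinal can be added to a condition as a new maximum. So by density the universe of $X_z$ is $\kappa$, and every small subset of $X_z$ has a strict upper bound. Also by density, $e_z(\alpha,\cdot)$ maps $\kappa$ onto $X_z\res\alpha$. Let $X=\prod_{z\in\cZ}X_z$. We define:
\begin{itemize}
\item $r_{z,\alpha}=\{i<\kappa\mid e_z(\alpha,i)=\alpha\}$, with the name $\dot r_{z,\alpha}=\{(p,\check\imath)\mid e_{p(z)}(\alpha,i)=\alpha\}$;
\item $R_z=\{r_{z,\alpha}\mid\alpha<\kappa\}$, with the name $\{\dot r_{z,\alpha}\mid\alpha<\kappa\}^\bullet$;
\item $r_x=\langle r_{z,x_z}\mid z\in\cZ\rangle$ for $x\in X$, with the obvious name $\dot r_x$.
\end{itemize}

The map $\alpha\mapsto r_{z,\alpha}$ is injective: if $\alpha\nleq\beta$ in a condition, we may set $e(\alpha,i)=\alpha\wedge\beta$ and $e(\beta,i)=\beta$ for an unused $i$. We use this map to copy the order of $X_z$, the function $e_z$ and the set $\Sigma_z$ to $R_z$. Since $\pi\dot r_{z,\alpha}=\dot r_{z,\pi_z\alpha}$ and nets are small, the sequence of these copies has a name in $\HS$ which is fixed by all of $\cG$. Whenever we use the generic structure inside $\fN$, we mean these copies.

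\begin{lemma}\label{lem:filters}
In $\fM[G]$, every filter of $X_z$ is generated by the range of a net in $\Sigma_z$. In particular it has a small coinitial subset.
\end{lemma}
\begin{proof}
Let $p$ force that $\dot F$ is a filter of $X_z$. Using $\kappa$-closure, choose $p\geq p_0\geq p_1\geq\cdots$ as follows, where $A_n=A_{p_n(z)}$. The condition $p_0$ forces some member of $A_0$ into $\dot F$. For every $c\in A_n$, either $p_{n+1}$ forces that $c$ is a lower bound of $\dot F$, or it forces into $\dot F$ some $v\in A_{n+1}$ with $c\nleq v$. Let $q$ be the union of the $p_n$, and let $A=\bigcup_nA_n$.

Suppose that $q\in G$. Then $F$ meets $A$, and every lower bound of $F\cap A$ in $A$ is a lower bound of $F$. Since $A\sqsubseteq X_z$, (E2) shows that $F\cap A$ is coinitial in $F$. By density, then, every filter is generated by the range of some net $d\in\fM$.

Take $p\in G$ with $\rng d\subseteq A_{p(z)}$. Any extension of $p$ either has a net parallel to $d$ in its $z$-th coordinate, or can be extended by adding $d$ and its tails. So $\Sigma_z$ contains a net parallel to $d$.
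\end{proof}

For $x\in X$ let $\fix(x)=\fix(\{(z,x_z)\mid z\in\cZ\})$. We say that $x$ \textbf{supports} a set $a\in\fN$ if $a$ has some name in $\HS$ which is fixed by $\fix(x)$. This relation between $r_x$ and $a$ is the interpretation of the class name
\[\{(\dot r_x,\dot a)^\bullet\mid x\in\kappa^\cZ,\ \dot a\in\HS\text{ is fixed by }\fix(x)\}^\bullet,\]
which is fixed by $\cG$. So the Symmetry Lemma applies to statements about supports, with $x$ moved to $\pi x$.

\begin{lemma}\label{lem:supports}
\begin{enumerate}
\item Let $E$ be small and let $\dot a\in\HS$ be fixed by $\fix(E)$. If $\alpha\leq x_z$ in $X_z$ for all $(z,\alpha)\in E$, then $x$ supports $\dot a^G$. In particular, the supports of any $a\in\fN$ form a non-empty upward closed subset of $X$.
\item For every $Y\in\fN$ there is an ordinal-valued function $\rho\in\fN$ with domain $\{(a,r_x)\mid a\in Y,\ x\text{ supports }a\}$, such that $\rho(\cdot,r_x)$ is injective for each $x$.
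\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\dot r_E=\langle\dot r_{z,\alpha}\mid(z,\alpha)\in E\rangle^\bullet$ and $\dot h=\{(\pi\dot r_E,\pi\dot a)^\bullet\mid\pi\in\cG\}^\bullet$. The name $\dot h$ is in $\HS$ and is fixed by $\cG$. It names a function $h$: if $\pi\dot r_E$ and $\pi'\dot r_E$ have the same value, then $\pi$ and $\pi'$ agree on $E$, so $\pi\dot a=\pi'\dot a$. Choose $j\colon E\to\kappa$ with $e_z(x_z,j(z,\alpha))=\alpha$. Then $j\in\fM$, and $\dot a^G=h(\dot r_E^G)$ is definable from $h$, $j$, $r_x$ and the generic structure. Apply Fact~\ref{fact:def}.

(2) When $E=\{(z,x_z)\mid z\in\cZ\}$ we may regard $h$ as a function on $\{r_y\mid y\in X\}$, and then $y$ supports $h(r_y)$ for every $y$. There is an ordinal $\beta$ such that whenever $x$ supports a member of $Y$, a name of rank less than $\beta$ witnesses this. Enumerate in $\fM$, as $\langle\dot h_\xi\mid\xi<\eta\rangle$, the names $\dot h$ arising in this way from all $x$ and all $\dot a$ of rank less than $\beta$. The sequence $\langle h_\xi\mid\xi<\eta\rangle$ is in $\fN$. Let $\rho(a,r_x)$ be the least $\xi$ with $h_\xi(r_x)=a$, if there is one.
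\end{proof}

\begin{lemma}\label{lem:meet}
If $x$ and $y$ support $a$, then so does $w=x\wedge y$.
\end{lemma}
\begin{proof}
Let $\dot a,\dot a'\in\HS$ be names for $a$ fixed by $\fix(x)$ and $\fix(y)$ respectively. Let $p\in G$ force $\dot a=\dot a'$, with $x_z,y_z\in A_{p(z)}$ for all $z$. Let $E=\bigcup_z\{z\}\times(A_{p(z)}\res w_z)$. We claim that
\begin{equation}\label{eq:coherent}
\text{if }\pi\in\fix(E)\text{ and }q\leq p,\pi p,\text{ then }q\forces\dot a=\pi\dot a.
\end{equation}
Granting this, $a=\bigcup\{(\pi\dot a)^G\mid\pi\in\fix(E),\ \pi p\in G\}$. This union is named by the set of pairs $(q,\dot u)$ such that for some $\pi\in\fix(E)$ we have $q\leq\pi p$, $\dot u$ appears in $\pi\dot a$, and $q\forces\dot u\in\pi\dot a$. That name is in $\HS$ and is fixed by $\fix(E)$, so $w$ supports $a$ by Lemma~\ref{lem:supports}(1).

To prove \eqref{eq:coherent} it suffices to find, for each such $q$, an extension which forces $\dot a=\pi\dot a$. We do the same thing in each coordinate, so we omit $z$. Partition $A_p$ into
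\[W=A_p\res w,\qquad U=(A_p\res x)\setminus W,\qquad V=(A_p\res y)\setminus W,\]
and the remainder $O$. Choose a copy $U'$ of $U$, a copy $V'$ of $V$, and copies $O_1,O_2,O_3$ of $O$, pairwise disjoint and all inside $\kappa\setminus A_q$. Let $\sigma_1,\sigma_2,\sigma_3$ be permutations of $\kappa$ which act as follows, each copy standing for one fixed bijection onto it:
\[
\begin{array}{c|cccc}
 &W&U&V&O\\\hline
\sigma_1&\id&U'&\id&O_1\\
\sigma_2&\id&U'&V'&O_2\\
\sigma_3&\id&\pi&V'&O_3
\end{array}
\]
As $q$ extends both $p$ and $\pi p$, we may form the substitutions
\[p_1=(\sigma_1p)[q\res y],\qquad p_2=(\sigma_2p)[q\res w],\qquad p_3=(\sigma_3p)[q\res\pi x].\]
Their universes are, respectively,
\[(A_q\res y)\cup U'\cup O_1,\qquad(A_q\res w)\cup U'\cup V'\cup O_2,\qquad(A_q\res\pi x)\cup V'\cup O_3.\]
So $q$ meets $p_1,p_2,p_3$ along $y,w,\pi x$ respectively, and $p_1$ meets $p_3$ along $y\wedge\pi x$. By the formula in Lemma~\ref{lem:amalg}(1),
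\[p_1\res\sigma_1x=(\sigma_1(p\res x))[q\res w]=p_2\res\sigma_1x,\qquad p_2\res\sigma_2y=(\sigma_2(p\res y))[q\res w]=p_3\res\sigma_2y.\]
Hence $p_1$ meets $p_2$ along $\sigma_1x$, and $p_2$ meets $p_3$ along $\sigma_2y$. By Lemma~\ref{lem:amalg}(2), the four conditions have a common extension.

Doing this in all coordinates, we obtain $\sigma_1,\sigma_2,\sigma_3\in\cG$ and a condition below $q,\sigma_1p,\sigma_2p,\sigma_3p$. It forces
\[\dot a=\dot a'=\sigma_1\dot a'=\sigma_1\dot a=\sigma_2\dot a=\sigma_2\dot a'=\sigma_3\dot a'=\sigma_3\dot a=\pi\dot a.\]
Indeed, the odd-numbered equalities are forced by $p$ and its three images. The others are equalities of names, since $y=\sigma_1y$, $\sigma_1x=\sigma_2x$, $\sigma_2y=\sigma_3y$ and $\sigma_3x=\pi x$.
\end{proof}

We write $b\ll c$ if $b_z<c_z$ in $X_z$ for every $z$. For every $b\in X$ there is such a $c$. The next lemma says that whatever happens over $b$ has a copy in any prescribed position relative to $c$.

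\begin{lemma}\label{lem:copy}
Let $b\ll c$, and let $\langle F_z\mid z\in\cZ\rangle\in\fM[G]$ be such that $F_z$ is a filter of $X_z$ with $c_z$ as a lower bound. Let $p\in G$, with $b_z\in A_{p(z)}$ for all $z$. Then there is $\pi\in\fix(b)$ such that $\pi p\in G$, and for all $z$ and all $u\in A_{p(z)}$:
\begin{enumerate}
\item if $u\leq b_z$, then $\pi_zu=u$;
\item if $u\nleq b_z$, then $F_z$ is the set of common upper bounds of $\pi_zu$ and $c_z$;
\item every member of $A_{p(z)}$ which is below $\pi_zu$ is below $b_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:filters}, choose small coinitial sets $H_z\subseteq F_z$. Let $q_0\in G$ extend $p$, with $H_z\cup\{c_z\}\subseteq A_{q_0(z)}$ for all $z$. Given $q\leq q_0$, choose $\pi$ so that $\pi_z$ fixes $A_{p(z)}\res b_z$ pointwise and moves the rest of $A_{p(z)}$ outside $A_{q(z)}$. Then
\[s_z=(\pi_zp(z))[q(z)\res b_z]\]
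meets $q(z)$ along $b_z$. Let $q'(z)$ be their graft along the filter of $A_{q(z)}$ generated by $H_z$. Then $q'\leq q,\pi p$. By density some such $q'$ is in $G$, and we take the corresponding $q$ and $\pi$.

Clause (1) is clear. Clause (3) holds because $A_{s_z}$ is downward closed in $B=A_{q'(z)}$ and $A_{s_z}\cap A_{q(z)}=A_{q(z)}\res b_z$. For (2), the members of $F_z$ are common upper bounds by construction. Conversely, let $v\in X_z$ be a common upper bound, and pick $t\in H_z$. Since $B\sqsubseteq X_z$, the point $v'=(v\wedge t)^B$ exists, and it is a common upper bound too. It is not in $A_{s_z}$, since $c_z$ is not. So $v'$ is a member of $A_{q(z)}$ above the new point $\pi_zu$. Therefore $v'\in F_z$, and hence $v\in F_z$.
\end{proof}

\begin{prop}\label{prop:ACWO}
$\ACWO$ holds in $\fN$. A point $b\in X$ supports $r_{z,\alpha}$ if and only if $\alpha\leq b_z$ in $X_z$. Consequently no $R_z$ is well-orderable in $\fN$.
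\end{prop}
\begin{proof}
Given $b$, fix $c\gg b$. We apply Lemma~\ref{lem:copy} with $F_z$ generated by $\{c_z\}$, so that $\pi_zu\leq c_z$ for all $u\in A_{p(z)}$.

Let $\langle Y_\xi\mid\xi<\eta\rangle$ be a sequence of non-empty sets, with a name $\dot Y\in\HS$ fixed by $\fix(b)$. Given $\xi$, take $\dot a\in\HS$ fixed by some $\fix(x)$, and $p\in G$ forcing $\dot a\in\dot Y(\check\xi)$, with $b_z,x_z\in A_{p(z)}$ for all $z$. The lemma gives $\pi$ such that $(\pi\dot a)^G\in Y_\xi$, and this set is supported by $\pi x\leq c$. So every $Y_\xi$ has a member supported by $c$. Choose the one with the least value of $\rho(\cdot,r_c)$, where $\rho$ is given by Lemma~\ref{lem:supports}(2) for $\bigcup_\xi Y_\xi$.

If $\alpha\leq b_z$, then $b$ supports $r_{z,\alpha}$ by Lemma~\ref{lem:supports}(1). Conversely, let $\dot a$ be fixed by $\fix(b)$, and let $p\in G$ force $\dot a=\dot r_{z,\alpha}$ and mention $\alpha$ and the coordinates of $b$. The lemma gives $\pi$ with $r_{z,\pi_z\alpha}=\dot a^G=r_{z,\alpha}$. So $\pi_z\alpha=\alpha$, and $\alpha\leq b_z$ by clause (3). Finally, a support of a well-ordering of $R_z$ would support all members of $R_z$, but $X_z$ has no maximum.
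\end{proof}

For $a\in\fN$ and $b\in X$ we define
\[\supp_z(a)=\{x_z\mid x\text{ supports }a\},\qquad T_b(a)=\{z\in\cZ\mid b_z\notin\supp_z(a)\}.\]
By Lemmas~\ref{lem:supports} and~\ref{lem:meet}, $\supp_z(a)$ is a filter of $X_z$. If $b$ supports a function $f$, then every support $x\geq b$ of $a\in\dom f$ supports $f(a)$. A support with $x_z=b_z$ can be enlarged in the other coordinates until $x\geq b$, so
\begin{equation}\label{eq:mono}
T_b(f(a))\subseteq T_b(a).
\end{equation}

We call $Y\in\fN$ \textbf{tame over} $b$ if $b$ supports $Y$, $\fM[G]\models|Y|\leq\kappa$, and every member of $Y$ has a support which agrees with $b$ in all but finitely many coordinates. In this case we put
\[\Delta_b(Y)=\{T\mid T\subseteq T_b(a)\text{ for some }a\in Y\}.\]
This is a downward closed family of finite subsets of $\cZ$, and it belongs to $\fM$. For $a\in Y$ and $x\geq b$ we have
\begin{equation}\label{eq:product}
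x\text{ supports }a\iff x_z\in\supp_z(a)\text{ for all }z.
\end{equation}
To see the implication from right to left, take a support of $a$ which agrees with $b$ outside a finite set $S$, and for each $z\in S$ a support whose $z$-th coordinate is $x_z$. The meet of these finitely many supports lies below $x$.

\begin{prop}\label{prop:classify}
Let $Y$ and $Y'$ be tame over $b$, with $\Delta_b(Y)=\Delta_b(Y')=\Delta$. If $\Delta\subseteq\{\varnothing\}$, then $\fN\models|Y|\leq\kappa$. Otherwise $\fN\models|Y|=|Y'|$.
\end{prop}
\begin{proof}
Let $\rho$ be given for $Y$ by Lemma~\ref{lem:supports}(2). In the first case $b$ supports every member of $Y$ by \eqref{eq:product}, so $\rho(\cdot,r_b)$ well-orders $Y$. Then $|Y|\leq\kappa$ in $\fN$, because cardinals are preserved.

In the second case fix $c\gg b$. A \textbf{pattern} is a sequence $\Phi=\langle F_z\mid z\in\cZ\rangle$, where $F_z$ is a filter of $X_z$ with $c_z$ as a lower bound, such that $T_\Phi=\{z\mid c_z\notin F_z\}$ belongs to $\Delta$. A pattern is determined by $c$ and finitely many filters, so by Lemma~\ref{lem:filters} the set $\Pi$ of all patterns is in $\fN$. Each $a\in Y$ has the pattern given by
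\[F_z=\{v\in\supp_z(a)\mid c_z\leq v\}.\]
This assignment is in $\fN$, since it can be read off $\dom\rho$. Let $Y_\Phi$ be the set of members of $Y$ with pattern $\Phi$. We show that $|Y|=|\Pi\times\kappa|$ in $\fN$. This suffices, as $\Pi$ depends only on $c$ and $\Delta$.

\emph{Each $Y_\Phi$ has size $\kappa$ in $\fM[G]$.} Let $W\subseteq Y_\Phi$ be small, possibly empty. We find a member of $Y_\Phi\setminus W$. Choose $a\in Y$ such that $T_b(a)$ is non-empty and includes $T_\Phi$, and choose small coinitial sets $H_z\subseteq\supp_z(a)$. Let $\dot a,\dot Y\in\HS$ be names for $a$ and $Y$, with $\dot Y$ fixed by $\fix(b)$. Take $p\in G$ which forces that $\dot a\in\dot Y$ and that $H_z$ generates $\supp_z(\dot a)$ for every $z$. We may assume that $A_{p(z)}$ includes $H_z\cup\{b_z\}$, as well as a coinitial subset of $\supp_z(a^*)$ for each $a^*\in W$.

Apply Lemma~\ref{lem:copy} to $p$ and $\Phi$, and let $a'=(\pi\dot a)^G$. Since $\pi p\in G$, we have $a'\in Y$, and $\pi_z[H_z]$ generates $\supp_z(a')$. In particular $T_b(a')=T_b(a)$. If $z\in T_b(a)$, then no member of $H_z$ is below $b_z$, so by clause (2) of the lemma the members of $\supp_z(a')$ above $c_z$ are exactly those of $F_z$. If $z\notin T_b(a)$ the same is true, because both filters contain $c_z$. Thus $a'\in Y_\Phi$.

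Suppose that $a'\in W$, and fix $z\in T_b(a)$ and $u\in H_z$. By the choice of $p$, some $v\in A_{p(z)}\cap\supp_z(a')$ lies below $\pi_zu$. Clause (3) gives $v\leq b_z$, contradicting $z\in T_b(a')$.

\emph{The sets $Y_\Phi$ can be well-ordered simultaneously in $\fN$.} Let $d=\langle d_z\mid z\in T_\Phi\rangle$ be such that $d_z\in\Sigma_z$ and $\rng d_z$ generates $F_z$. There is such a $d$ by Lemma~\ref{lem:filters}. For $i\in\prod_{z\in T_\Phi}\dom d_z$, let $x(d,i)\in X$ have the coordinate $d_z(i_z)$ for $z\in T_\Phi$, and $c_z$ elsewhere. By \eqref{eq:product}, $x(d,i)$ supports every $a\in Y_\Phi$. We call the function
\[i\mapsto\rho(a,r_{x(d,i)})\]
a \textbf{code} of $a$. Codes are small, so they all lie in one set of $\fM$. Fix a well-ordering of that set in $\fM$, and assign to $a$ its least code, as $d$ ranges over all the possibilities. This defines a function on $Y$ which belongs to $\fN$.

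The function is injective on each $Y_\Phi$. For suppose that $a,a'\in Y_\Phi$ have the same code, through $d$ and $d'$ respectively. The nets $d_z$ and $d'_z$ are parallel members of $\Sigma_z$, so they intersect. Hence there is $i$ such that $x(d,i)$ and $x(d',i)$ are the same point $x$. Then $\rho(a,r_x)=\rho(a',r_x)$, and so $a=a'$.

The resulting well-orderings have order types in $[\kappa,\kappa^+)$. In $\fM$ we can choose a bijection with $\kappa$ for each ordinal in this interval. This gives a bijection in $\fN$ between $Y$ and $\Pi\times\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
Only (1) and (2) remain. By Proposition~\ref{prop:ACWO}, $D_Q$ is tame over every $b$, and
\[\Delta_b(D_Q)=\{\varnothing\}\cup\{\{z\}\mid z\in Q\}.\]
Let $f\in\fN$ map $D_{Q'}$ onto $Y$, and let $b$ support $f$. Then $Y$ is tame over $b$, and $\Delta_b(Y)\subseteq\Delta_b(D_{Q'})$ by \eqref{eq:mono}. If $Y=D_Q$ this means that $Q\subseteq Q'$, which proves (1). In general it means that $\Delta_b(Y)=\Delta_b(D_Q)$ for some $Q$. By Proposition~\ref{prop:classify}, either $|Y|=|D_Q|$, or $|Y|\leq\kappa=|D_\varnothing|$.
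\end{proof}

\section{Computing All the Cardinals}

Suppose now that $\cZ$ is finite. For $T\subseteq\cZ$ let $R_T=\prod_{z\in T}R_z$. These sets are pairwise disjoint, and $R_\varnothing$ is a singleton. A function $\mu$ from $\power(\cZ)$ to the well-ordered cardinals is \textbf{admissible} if $T\subseteq T'$ implies $\mu(T)\geq\mu(T')$, and for $T\neq\varnothing$ either $\mu(T)=0$ or $\mu(T)\geq\kappa$. We put
\[S_\mu=\bigcup_{T\subseteq\cZ}R_T\times\mu(T).\]

\begin{theorem}\label{thm:all}
If $\cZ$ is finite, then in $\fN$ every set is equinumerous with $S_\mu$ for exactly one admissible $\mu$, and
\[|S_\mu|\leq|S_\nu|\iff|S_\mu|\leq^*|S_\nu|\iff\mu(T)\leq\nu(T)\text{ for all }T\subseteq\cZ.\]
In particular $\fN\models\PPr$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:ACWO}, for $t=\langle r_{z,\alpha_z}\mid z\in T\rangle$ and any ordinal $\gamma$ we have
\[T_b((t,\gamma))=\{z\in T\mid\alpha_z\nleq b_z\}.\]
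This is a subset of $T$, and it equals $T$ for a suitable $t$. So for every downward closed $\Delta\subseteq\power(\cZ)$, the set $K_\Delta=\bigcup_{T\in\Delta}R_T\times\kappa$ is tame over every $b$, and $\Delta_b(K_\Delta)=\Delta$.

Let $Y\in\fN$, with $\rho$ as in Lemma~\ref{lem:supports}(2). Let $Y_\xi$ be the set of $a\in Y$ for which $\xi$ is the least value of $\rho(a,\cdot)$. This is a well-ordered partition of $Y$ in $\fN$. Each $Y_\xi$ has at most $|X|=\kappa$ members in $\fM[G]$, so it is tame over any of its supports, $\cZ$ being finite. By Proposition~\ref{prop:classify}, each $Y_\xi$ is equinumerous with an ordinal or with some $K_\Delta$. Choose such bijections by $\ACWO$, and collect the copies of each $R_T$. This gives $|Y|=|S_\mu|$ for some $\mu$. As the families $\Delta$ are downward closed, $\mu$ is admissible.

If $\mu\leq\nu$ pointwise, then $S_\mu\subseteq S_\nu$. Conversely, let $f\in\fN$ map $S_\nu$ onto $S_\mu$, and let $b$ support $f$. Given $T$, choose $t\in R_T$ with $T_b(t)=T$. By \eqref{eq:mono}, all preimages of members of $\{t\}\times\mu(T)$ lie in $\bigcup_{T'\supseteq T}R_{T'}\times\nu(T')$. By admissibility, this set has size $\nu(T)$ in $\fM[G]$. Since cardinals are preserved, $\mu(T)\leq\nu(T)$. Uniqueness follows.
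\end{proof}

\section{Extensions of the Theorem}\label{sec:ext}

We begin with the questions about decreasing sequences and antichains.

\begin{theorem}\label{thm:wqo}
For every cardinal $\lambda$ of $\fM$ there is a transitive model $\fN\supseteq\fM$ of $\ZF+\DC_\lambda+\ACWO+\PPr+\lnot\AC$, with the same ordinals and no new $\lambda$-sequences of ordinals, in which every non-empty class of cardinals has a minimal element and every antichain of cardinals is finite. This holds for both $\leq$ and $\leq^*$.
\end{theorem}
\begin{proof}
Take a regular uncountable $\kappa>\lambda$, arrange that $\kappa^{<\kappa}=\kappa$, and let $\cZ$ be a singleton. By Theorem~\ref{thm:all} the two orders coincide, and the cardinals are definably isomorphic to a subclass of $\Ord\times\Ord$. In any non-empty subclass of $\Ord\times\Ord$ the lexicographically least element is minimal. If an antichain is listed by increasing first coordinates, then its second coordinates strictly decrease, so it is finite.
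\end{proof}

The next theorem shows that no failure of choice embeds fewer partially ordered sets than this one. An embedding into the cardinals of a model is required to belong to that model.

\begin{theorem}\label{thm:unavoidable}
Let $P\in\fM$ be a partially ordered set, and let $\lambda$ be a cardinal of $\fM$. The following are equivalent.
\begin{enumerate}
\item In $\fM$, $P$ embeds into $\alpha\times\alpha$ for some ordinal $\alpha$.
\item $P$ embeds into the cardinals of every transitive model of $\ZF+\lnot\AC$ which includes $\fM$.
\item $P$ embeds into the cardinals of every transitive model of $\ZF+\DC_\lambda+\PPr+\lnot\AC$ which includes $\fM$.
\end{enumerate}
The same is true with $\leq^*$ in place of $\leq$.
\end{theorem}
\begin{proof}
Clearly (2) implies (3). Assume (3), and use the model in the proof of Theorem~\ref{thm:wqo} for $\max(\lambda,|P|)$. We obtain an embedding of $P$ into $\Ord\times\Ord$. It is small, so it belongs to $\fM$, and (1) holds.

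To see that (1) implies (2) we work in $\ZF$, adapting the Hartogs-style argument used for finite antichains in \cite{FO}. Let $Y$ be a set which is not well-orderable. Every set fails to map onto all sufficiently large alephs. So we can define increasing sequences of alephs $\langle\mu_\xi\mid\xi\leq\alpha\rangle$ and $\langle\nu_\zeta\mid\zeta<\alpha\rangle$ such that
\[\mu_\xi\nleq^*|Y\times\mu_{\xi'}|\text{ for }\xi'<\xi,\qquad\nu_0\nleq^*|Y\times\mu_\alpha|.\]
The sets $M_{\xi,\zeta}=(Y\times\mu_\xi)\cup\nu_\zeta$ increase with $(\xi,\zeta)\in\alpha\times\alpha$. Suppose that $f$ maps $M_{\xi',\zeta'}$ onto $M_{\xi,\zeta}$. The part of $\nu_\zeta$ covered by $f[Y\times\mu_{\xi'}]$ has size less than $\nu_0$, and the rest has size at most $\nu_{\zeta'}$. Hence $\zeta\leq\zeta'$. If $\xi'<\xi$, then $f[Y\times\mu_{\xi'}]$ misses $Y\times\{\gamma\}$ for some $\gamma<\mu_\xi$. This copy of $Y$ is then a subset of the well-orderable set $f[\nu_{\zeta'}]$, which is impossible. So $\xi\leq\xi'$, and $\alpha\times\alpha$ embeds into the cardinals under both orders.
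\end{proof}

The usual translation to relative consistency gives the following, if $\ZF$ is consistent. For a finite partial order $P$ which is not a chain, the statement ``$P$ does not embed into the cardinals'' is equivalent over $\ZF$ to the axiom of choice if and only if $P$ embeds into a product of two chains. The theorems of Hartogs and of Tarski are the case of antichains.

We obtained the Partition Principle only for finite $\cZ$. This restriction cannot be removed.

\begin{prop}\label{prop:noPP}
Assume $\ZF+\ACWO+\PPr$. Let $\kappa$ be an aleph such that $\kappa^\omega$ is well-orderable, and let $\langle Y_n\mid n<\omega\rangle$ be a sequence of sets which are not well-orderable. Then for some $m\neq n$ there is a set which injects into both $Y_m$ and $Y_n$, but not into $\kappa$.
\end{prop}
\begin{proof}
Suppose not. Let $U$ be the quotient of $\prod_nY_n$ by eventual equality. By $\PPr$ there is an injection of $U$ into $\prod_nY_n$. Let $W_n\subseteq Y_n$ be the range of its $n$-th coordinate.

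The set $U$, and hence $W_n$, is an image of $\prod_{m\neq n}Y_m$. So there is an injection of $W_n$ into this product. The range of its $m$-th coordinate is a subset of $Y_m$, and by $\PPr$ it injects into $W_n\subseteq Y_n$. Therefore it injects into $\kappa$. Countable choice now gives $|W_n|\leq|\kappa^\omega|$, and then $|U|\leq|(\kappa^\omega)^\omega|=|\kappa^\omega|$.

Thus $U$ is well-orderable, and by $\ACWO$ we can choose a representative from each class. The $n$-th coordinates of the representatives form a well-orderable set $V_n\subsetneq Y_n$. A member of $\prod_n(Y_n\setminus V_n)$ is equivalent to no representative, which is a contradiction.
\end{proof}

Apply this to the sets $D_{\{z\}}$, for countably many $z$. We see that for infinite $\cZ$, $\PPr$ fails in every model with the properties listed in Theorem~\ref{thm:interval}. We have not determined the cardinals above $|D_\cZ|$ in that case, and we do not know whether $\PPr$ is consistent with an infinite antichain, or an infinite decreasing sequence, of cardinals.

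\end{document}
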